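\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\bone}{\mathbf 1}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cG}{\mathscr G}
\newcommand{\cT}{\mathscr T}
\newcommand{\sA}{\mathsf A}
\newcommand{\sK}{\mathsf K}
\newcommand{\id}{\mathsf{id}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\uHom}{\underline{\Hom}}
\newcommand{\RG}{\mathrm{R\Gamma}}

\begin{document}

\title{Smooth and proper Calabi--Yau categories from ball quotients}
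\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact quotient of the complex $n$-ball, $n\geq2$, by a torsion-free arithmetic unitary group of the simplest type. We construct a $\Z/2\Z$-graded dg category from the totally geodesic Lagrangians of $X$. We prove that it is smooth, proper and Calabi--Yau, that its Hodge-de Rham spectral sequence degenerates, and that the Hochschild cohomology of its versal deformation is the big quantum cohomology ring of $X$. The construction uses a sheaf-theoretic Weil representation and requires no degeneration of $X$.
\end{abstract}

\section{Introduction}

\paragraph{Categorical invariants and their input.}
Kontsevich~\cite{Kon} proposed that the Gromov--Witten theory of a compact symplectic manifold should come from a category, and that its quantum cohomology should be the Hochschild cohomology of that category. Much is now known about passing from a category to invariants. In genus zero one has the categorical primitive forms of C\u ald\u araru--Li--Tu~\cite{CLT}, and in all genera the invariants of Costello~\cite{Cos} and C\u ald\u araru--Tu~\cite{CT}. Both constructions start from a smooth and proper Calabi--Yau category with degenerate Hodge-de Rham spectral sequence.

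The reach of the theory thus depends on the supply of such categories. He--Yang~\cite{HY} realize every semisimple cohomological field theory with flat unit, and ask which others occur. Outside the semisimple case, the basic examples are matrix factorizations~\cite{Dyc}, Calabi--Yau varieties, and Fukaya categories for which generation is known. Among the last are those of curves~\cite{Sei,Efi,PS} and of Calabi--Yau hypersurfaces~\cite{She}. General consequences of generation are proved in~\cite{Gan,AFOOO}. Generation itself is usually established using a degeneration, a Lefschetz pencil, or a decomposition into pairs of pants.

\paragraph{Ball quotients.}
We study varieties for which no degeneration is available. Let $E_0\neq\mathbb Q$ be a totally real field and $E$ a totally imaginary quadratic extension. Fix $n\geq2$ and a diagonal Hermitian form $h$ on $E^{n+1}$, of signature $(n,1)$ at one place and definite at the others. Let $\Gamma\subset U(h,E)$ be a torsion-free group commensurable with $U(h,\mathcal O_E)$. It acts freely and cocompactly on the complex $n$-ball $B$, and
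\[X=\Gamma\backslash B\]
is a rigid projective manifold with ample canonical class. It has no rational curves, so its big quantum product is the cup product, which is nowhere semisimple. It contains many immersed compact real hyperbolic $n$-manifolds. These are totally geodesic and Lagrangian.

\paragraph{The present paper.}
Our main result is the following.

\begin{Theorem}\label{thm:main}
There is a $\Z/2\Z$-graded dg category $\cA_X$ over $\C$, whose objects are attached to the compact immersed totally geodesic Lagrangians of $X$, with the following properties.
\begin{itemize}
\item[(1)] It is smooth and proper. In particular, finitely many of its objects split-generate it.
\item[(2)] The circle acts trivially on its Hochschild chain complex, and it has a Calabi--Yau structure $\omega\in HC^-_*(\cA_X)$ of parity $n$.
\item[(3)] There is an isomorphism of algebras $H^*(X,\C)\cong HH^*(\cA_X)$.
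\item[(4)] It has a versal deformation over the formal supermanifold $H^*(X,\C)$, for which the induced multiplication on the tangent sheaf is the big quantum product of $X$.
\end{itemize}
\end{Theorem}

Thus $\cA_X$ satisfies the hypotheses of the categorical theory, and it has the Hochschild cohomology that Kontsevich predicted for the Fukaya category of $X$. We define $\cA_X$ using sheaves, and we do not prove that it agrees with the Floer-theoretic Fukaya category. Part (4) concerns the multiplication only. We do not compute flat coordinates or higher genus invariants.

\paragraph{The method.}
The ball is a symplectic reduction of $\C^{n,1}$ by the circle $S$ of scalars. We quantize $\C^{n,1}$ by Tamarkin's category $\cT$, on which $U(n,1)$ acts by a categorical Weil representation, and take invariants under $\Gamma\times S$. The result is a large category with no evident finiteness. The main tool is a contraction principle (Proposition~\ref{prop:contraction}). It says that, after taking invariants under a cocompact lattice, the global sections of a suitable sheaf on a vector space agree with its stalk at the origin. For lattices in $SO(n,1)$ this makes the Lagrangians compact objects. For $\Gamma$ itself it gives smoothness and the Calabi--Yau property. Hochschild homology is then computed by a trace formula in which only the identity of $\Gamma$ contributes.

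\paragraph{Related work.}
The category $\cT$ and its Fourier transform are due to Tamarkin~\cite{Tam}; see also~\cite{DA,Sch}. Quantization of symplectic maps by sheaves goes back to~\cite{Tam,GKS}, and we treat the Maslov obstruction as in~\cite{NS}. For kernels and traces on Tamarkin categories see~\cite{KSZ}. Large microlocal categories for closed symplectic manifolds were proposed in~\cite{Tam2,Tsy}; the point here is finiteness. Sheaf-theoretic Weil representations over finite fields appear in~\cite{GH}. Our families of majorants are those used for theta series by Siegel and by Kudla--Millson~\cite{KM}. For $n=1$, the picture of geodesics in the disc recalls the continuous cluster category of Igusa--Todorov~\cite{IT}.

\paragraph{Contents of the paper.}
Section~\ref{sec:weil} sets up the Weil representation, and Section~\ref{sec:contraction} proves the contraction principle. In Section~\ref{sec:category} we define $\cA_X$ and prove properness and generation. In Section~\ref{sec:hochschild} we compute the Hochschild invariants and prove Theorem~\ref{thm:main}.

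\paragraph{Notations and Conventions.}
All functors are derived. We regard $\Z/2\Z$-graded dg categories as linear over $\K=\C[v^{\pm1}]$, $|v|=2$. Homotopy invariants and coinvariants are written $(-)^{h\Pi}$ and $(-)_{h\Pi}$. The symbol $\int$ denotes direct image with proper supports.

Put $V=\C^{n+1}$ with its form $h$ of signature $(n,1)$, and let $\mu(w)=h(w,w)$, $G=U(h)$ and $S=\{e^{i\theta}\}\subset G$. With $W=\R^{n+1}$, we identify $V=W\oplus iW$ with $T^*W$ using $\mu|_W$. The symplectic form is $\pm\operatorname{Im}h$, and the Hamiltonian of $S$ is $\pm\mu/2$. The ball $B$ is the set of negative lines in $V$. A \emph{real form} is a Lagrangian subspace $\ell=gW$ with $g\in G$. Its negative lines form a totally geodesic real hyperbolic $n$-space $H_\ell\subset B$. We write $H=H_W$.

\section{The Weil representation}\label{sec:weil}

In this section we let $G$ act on a category of sheaves, and we prove a vanishing lemma for averages over $S$.

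\paragraph{Tamarkin's category.}
Let $\T$ be the category of sheaves $F$ of $\K$-modules on $\R_t$ for which $F\star\K_{[0,\infty)}\to F$ is an isomorphism. It is symmetric monoidal under the convolution $\star$, with unit $\bone=\K_{[0,\infty)}$. The functor $M\mapsto M\otimes\bone$ embeds $\K$-modules fully faithfully in $\T$.

For a manifold $M$, the category $\Sh(M,\T)$ is a full subcategory of $\Sh(M\times\R,\K)$, and it has the six operations. A continuous function $\varphi$ on $M$ defines an invertible object
\[e^\varphi=\K_{\{t\geq\varphi\}},\qquad e^\varphi\otimes e^\psi=e^{\varphi+\psi}.\]
For $\varphi\leq\psi$, restriction gives a \emph{continuation map} $e^\varphi\to e^\psi$. If $M$ is contractible, this map generates $\Hom(e^\varphi,e^\psi)\cong\K$. The objects $e^c$, $c\in\R$, generate $\T$. We write $\uHom$ and $\RG$ for morphisms and sections with values in $\T$.

We use two standard facts~\cite{Tam,DA,KSZ,Sch}.
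\begin{itemize}
\item[(T1)] Colimit-preserving $\T$-linear functors $\Sh(M,\T)\to\Sh(M',\T)$ are the same as kernels in $\Sh(M\times M',\T)$. The trace of an endofunctor is the integral of its kernel over the diagonal.
\item[(T2)] For a real vector space $N$, the Fourier transform with kernel $e^{\langle x,y\rangle}$ is an equivalence $\Sh(N,\T)\to\Sh(N^*,\T)$. Its inverse has kernel $e^{-\langle x,y\rangle}[\dim N]$.
\end{itemize}
The second fact is an identity of kernels, so it also holds with parameters, and equivariantly in the parameters. The Fourier transform is right adjoint to its inverse. It may therefore be computed with the ordinary direct image in place of $\int$.

Computing stalks gives $\int_\R e^{x^2}=\bone$ and $\int_\R e^{-x^2}=\bone[-1]$. More precisely, as a sheaf in $c\in\R$,
\begin{equation}\label{eq:gauss}
\int_\R e^{cx^2}\cong\bone_{\{c\leq0\}}[-1]\oplus\bone_{\{c>0\}}.
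\end{equation}
The two pieces are identified by continuation to $c=0$ and by restriction to $x=0$. The extension between them is defined over $\Z$, where it vanishes for degree reasons.

\paragraph{Gaussian sheaves.}
A smooth family of Lagrangian subspaces $\ell\subset T^*N$ has, locally in the parameter, a quadratic generating function $Q(x,y)$. This means that $\partial_yQ$ is surjective and $\ell=\{(x,\partial_xQ):\partial_yQ=0\}$. We call $E_\ell=\int_y e^Q$ the \emph{Gaussian sheaf} of $\ell$.

Locally in the parameter, $E_\ell$ is independent of $Q$ up to shift. Indeed, multiply by a suitable fixed $e^\psi$, with $\psi$ quadratic, and apply the Fourier transform. The Lagrangians become graphs of differentials $d\varphi$. The generating function is then nondegenerate in the auxiliary variables, and completing the square gives a shift of $e^\varphi$. The same applies to affine Lagrangians with a chosen primitive.

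Put $\cT=\Sh(W,\T)$, and let $J$ be the semidirect product of $G$ with the Heisenberg group of $V$.

\begin{Proposition}\label{prop:weil}
The Lie group $J$ acts on $\cT$ by a kernel $\sK\in\Sh(J\times W\times W,\T)$ such that $\sK_g$ is a Gaussian sheaf of the graph of $g$. On the spin double cover of $SO_0(n,1)\subset G$, this action agrees with the one induced by the linear action on $W$.
\end{Proposition}

\begin{proof}
Work first with coefficients in $\Z$. Generating functions add under composition, and by (T2) the Gaussian sheaf of the diagonal is a shift of the identity kernel. Hence the Gaussian kernels of elements of $J$ are invertible and compose according to the group law. They are locally unique up to shift, and their automorphisms are locally $\pm1$. So they form a central extension of $J$ by the Picard groupoid $\Pic(\Z)$, which has $\pi_0=\Z$ and $\pi_1=\{\pm1\}$. This extension is classified by a map $BJ\to B^2\Pic(\Z)$, and $BJ\simeq BU(n)\times BU(1)$.

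The group $\pi_1(J)$ is generated by full turns of single coordinates. A quarter turn acts by a shifted Fourier transform in one variable, so a full turn acts by an even shift. Also $H^3(BJ,\Z/2\Z)=0$. The extension therefore reduces to an extension by the group of even shifts. These are coherently trivialized over $\K$, which gives the action.

Over $SO_0(n,1)$ the linear action also splits the extension. The two splittings differ by a class in $H^2(BSO_0(n,1),\Z/2\Z)$, which vanishes on the spin cover.
\end{proof}

We abbreviate $\sK_{e^{i\theta}}$ to $\sK_\theta$. We shall use the following observation several times.
\begin{itemize}
\item[$(*)$] An action of $G$, of a circle, or of their product on an invertible $\K$-module is trivial.
\end{itemize}
Indeed, $BGL_1(\K)$ has $\pi_1=\C^*$, and its higher homotopy groups are $\C$-vector spaces in odd degrees. The classifying spaces in question are simply connected and have no odd cohomology.

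\paragraph{Symbols.}
Embed $V$ in the Heisenberg group by the exponential map. The functor
\[\Sh(V,\T)\longrightarrow\End(\cT),\qquad N\longmapsto\int_{w\in V}N_w\otimes\sK_w\]
is a partial Fourier transform followed by a linear change of variables, so it is an equivalence. Denote its inverse by $\sigma$. It intertwines conjugation by $G$ with the linear action on $V$. The Heisenberg relation and (T2) give
\begin{equation}\label{eq:symbol}
\sigma(\id)=\bone_{\{0\}},\qquad \Tr F=\sigma(F)_0[n+1],\qquad
\sigma(FF')_0=\int_{w\in V}\sigma(F)_w\otimes\sigma(F')_{-w}.
\end{equation}
Completing the square gives, as a family over $0<\theta<2\pi$,
\begin{equation}\label{eq:mehler}
\sigma(\sK_\theta)=e^{c(\theta)\mu},
\end{equation}
where $c(\theta)$ is a fixed nonzero multiple of $\cot(\theta/2)$. To check the parity of the shift, take $\theta=\pi$. The functor $\sK_\pi$ is the square of a shifted Fourier transform, so it equals $(-1)^*[n+1]$ and has trace $\bone[n+1]$. By $(*)$, the identifications \eqref{eq:symbol} and \eqref{eq:mehler} are $G$-equivariant.

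\paragraph{Invariants.}
Let a Lie group $\Pi$ act on $\cT$ through $G$. The category $\cT^{h\Pi}$ consists of modules over the algebra $\sA_\Pi=\int_\Pi\sK_g[\dim\Pi]$. Its endofunctors are the $\sA_\Pi$-bimodules, that is, the $\Pi\times\Pi$-equivariant kernels $F\in\End(\cT)$. The identity functor corresponds to $\sA_\Pi$, which is induced from $\id_\cT$ along the diagonal. We have
\begin{equation}\label{eq:invariants}
\uHom(\id_{\cT^{h\Pi}},F)=\uHom(\id_\cT,F)^{h\Pi},\qquad
\Tr_{\cT^{h\Pi}}F=(\Tr_\cT F)_{h\Pi},
\end{equation}
with $\Pi$ acting by conjugation. The first formula is adjunction, and the second is the cyclic bar construction.

\paragraph{A vanishing lemma.}
For a Lagrangian subspace $\ell\subset V$ and $F\in\cT$, put $\langle\ell,F\rangle=\int_WE_{\bar\ell}\otimes F$, where $\bar\ell$ is the complex conjugate of $\ell$. Up to shift, this is the stalk $F_0$ when $\ell=iW$, and it is $\int_WF\otimes e^\varphi$ when $\ell$ is the graph of $-d\varphi$.

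\begin{Lemma}\label{lem:vanishing}
\begin{itemize}
\item[(a)] For real forms $\ell,\ell'$, the object $\langle\ell,\sA_SE_{\ell'}\rangle$ is a perfect $\K$-module. It vanishes if the closures of $H_\ell$ and $H_{\ell'}$ in the closed ball are disjoint.
\item[(b)] For $1\neq\gamma\in\Gamma$ we have $\Tr(\sA_S\sK_\gamma)=0$.
\end{itemize}
\end{Lemma}

\begin{proof}
In both cases the object is $\int_S\cG[1]$, where $\cG$ is locally a shift of $\int e^{Q_\theta}$ for a real analytic family of quadratic forms $Q_\theta$. The kernel of $Q_\theta$ is $\ell\cap e^{i\theta}\ell'$ in case (a), and the fixed space of $e^{i\theta}\gamma$ in case (b). By the Hamilton--Jacobi equation, $\partial_\theta Q_\theta$ restricts on this kernel to $\pm\mu/2$, with a sign independent of $\theta$. Call $\theta$ a \emph{crossing} if the kernel is nonzero.

Diagonalize $Q_\theta$ analytically in $\theta$. Then $\cG$ is locally a tensor product of analytic pullbacks of \eqref{eq:gauss}. It is therefore a constructible sheaf of perfect $\K$-modules, and $\int_S\cG$ is perfect.

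Suppose that there is a crossing, and that $\mu$ is positive definite on the kernel at every crossing. Then all eigenvalues pass through zero transversally and in the same direction. By \eqref{eq:gauss}, $\cG$ is a direct sum of rank one sheaves on the half-open arcs between consecutive crossings. Hence $\int_S\cG=0$.

It remains to check these two conditions. Every element of $U(n,1)$ has an eigenvalue of modulus one, because $n\geq2$. In case (b) this provides a crossing. Moreover $\gamma$ is loxodromic, so its eigenvectors with eigenvalues of modulus one are positive.

In case (a), let $\kappa,\kappa'$ be the conjugations fixing $\ell,\ell'$. The element $\kappa'\kappa\in G$ has an eigenspace with some eigenvalue $e^{-2i\theta}$. This eigenspace is stable under $\kappa$, and its real points lie in $\ell\cap e^{i\theta}\ell'$. So there is a crossing. Finally, a nonzero vector of $\ell\cap e^{i\theta}\ell'$ with $\mu\leq0$ would span a common point of the two closures.
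\end{proof}

\section{The contraction principle}\label{sec:contraction}

We treat two cases at once. The pair $(Y,D)$ denotes either $(W,H)$ or $(V,B)$, so that $D$ is the space of negative real or complex lines in $Y$.

\paragraph{Null sheaves.}
Call $F\in\Sh(Y,\T)$ \emph{null} if both $\mu_!F$ and $\mu_*F$ are supported at $0\in\R$.

\begin{Lemma}\label{lem:null}
Every object of $\cT^{hS}$ is null on $W$. The symbol of every $S\times S$-equivariant kernel is null on $V$.
\end{Lemma}

\begin{proof}
On $W$, the family $e^{c\mu}$, $c\in\R$, is a reparametrization of $\sK_\theta\bone_W$, $|\theta|<\pi/2$. Likewise the functionals $\int_W(-)\otimes e^{c\mu}$ are a reparametrization of $\int_W\sK_\theta(-)$. On $V$ the corresponding statements, with $0<\theta<2\pi$, follow from \eqref{eq:symbol} and \eqref{eq:mehler}.

Equivariance now has two consequences. First, $\int_YF\otimes e^{c\mu}$ is a constant sheaf in $c$. It is the Fourier transform of $\mu_!F$, so $\mu_!F$ is supported at $0$. Second, for $N\in\Sh(\R,\T)$ with Fourier transform $\widehat N$,
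\[\Hom(\widehat N,\mu_*F)=\Hom\Big(\int_cN\otimes e^{c\mu},F\Big)
=\Hom\Big(\Big(\int_cN\Big)\otimes\bone_Y,F\Big).\]
This vanishes whenever $\widehat N_0=\int_cN$ vanishes. So $\mu_*F$ restricts to zero on $\R\setminus0$.
\end{proof}

\paragraph{Majorants.}
For $p\in D$, choose a vector $e_p$ spanning $p$ with $\mu(e_p)=-1$. The form
\[|w|_p^2=\mu(w)+2|h(w,e_p)|^2\]
is positive definite on $Y$. As a function of $p$, it has infimum $|\mu(w)|$. For $w\neq0$ its sublevel sets are
\begin{itemize}
\item[---] balls about the point $[w]$, if $\mu(w)<0$;
\item[---] horoballs, if $\mu(w)=0$;
\item[---] tubes about the totally geodesic hyperplane $w^\perp$, if $\mu(w)>0$.
\end{itemize}
In particular they are convex. Let $\pi:Y\times D\times\R_{>0}\to D\times\R_{>0}$ be the projection, and define
\[\Theta(F)=\pi_*\big(F\otimes e^{s|w|_p^2}\big),\qquad (p,s)\in D\times\R_{>0}.\]

\begin{Proposition}\label{prop:contraction}
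\begin{itemize}
\item[(a)] There is a natural isomorphism $\Theta(F)\cong\pi_!(F\otimes e^{s|w|_p^2})$. In particular, $\Theta$ preserves both sums and products.
\item[(b)] If $F$ is null, the direct image of $\Theta(F)$ to $\R_{>0}$ is constant with value $\RG(Y,F)$.
\item[(c)] Let a discrete group $\Lambda$ act linearly on $Y$, preserving $h$. Suppose that it acts freely, properly and cocompactly on $D$, preserving orientation. For null $\Lambda$-equivariant $F$ there is a natural isomorphism
\[\RG(Y,F)^{h\Lambda}\cong(F_0)_{h\Lambda}[-\dim D].\]
If $Y=V$ and $F$ is $\Lambda\times S$-equivariant, this isomorphism is $S$-equivariant.
\end{itemize}
\end{Proposition}

\begin{proof}
(a) The map $Y\times D\to\R\times D$, $(w,p)\mapsto(|w|_p^2,p)$, is proper. After pushing forward along it, the two sides become the two versions of the Fourier transform in the variable $\R$. These agree by (T2), equivariantly in $D$. The version with $\pi_!$ preserves sums, and the version with $\pi_*$ preserves products.

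(b) Continuation and integration over $D$ give a map
\begin{equation}\label{eq:negative}
\int_De^{-s|w|_p^2}[\dim D]\longrightarrow e^{-s|\mu(w)|}.
\end{equation}
The stalk of the source at $(w,s,t)$ is the shifted compactly supported cohomology of the complement of the open convex set $\{p:s|w|_p^2<-t\}$. It is zero if that set is nonempty, and it is $\K$ otherwise. The set is empty exactly when $t\geq-s|\mu(w)|$. So \eqref{eq:negative} is an isomorphism.

By adjunction, the ordinary direct image of $F\otimes e^{s|w|_p^2}$ along $D$ is then $F\otimes e^{s|\mu|}$. Pushing forward along $\mu:Y\to\R_r$ gives $\mu_*F\otimes e^{s|r|}$. Since $\mu_*F$ is supported at $r=0$, the factor $e^{s|r|}$ has no effect. This proves (b).

(c) The sheaf $\Theta(F)$ descends to $(\Lambda\backslash D)\times\R_{>0}$. By (b), its direct image to $\R_{>0}$ is constant with value $\RG(Y,F)^{h\Lambda}$. We compute the stalk at $s=1$ using (a) and proper base change, which applies because $\Lambda\backslash D$ is compact. The result is
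\[\RG(Y,F)^{h\Lambda}\cong\Big(\int_YF\otimes N\Big)_{h\Lambda},\qquad N=\int_De^{|w|_p^2}.\]

The list of sublevel sets determines $N$. Over the origin it is $\bone[-\dim D]$. Over the rest of the null cone it vanishes, since a closed horoball has no compactly supported cohomology. Over $\{\mu<0\}$, restriction to $p=[w]$ identifies it with $e^{|\mu|}$. Over $\{\mu>0\}$, restriction to $p\in w^\perp$ identifies it with a fixed shift of $e^{|\mu|}$. Here we use that the hyperplanes $w^\perp$ form an oriented family of cells.

Since $\mu_!F$ is supported at $0$, the last two regions contribute nothing to $\int_YF\otimes N$. Restriction to the origin is therefore an isomorphism $\int_YF\otimes N\to F_0[-\dim D]$. In the case $Y=V$, the circle preserves each majorant and acts trivially on $D$, so every step is $S$-equivariant.
\end{proof}

\section{The category $\cA_X$}\label{sec:category}

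Put $\Pi=\Gamma\times S$ and $\cC=\cT^{h\Pi}$. In this section we show that $\cC$ is obtained from a proper $\K$-linear category by extension of scalars to $\T$.

\paragraph{Closed Lagrangians.}
A real form $\ell=gW$ is \emph{closed} if some subgroup $\Lambda\subset\Gamma\cap gSO_0(n,1)g^{-1}$ acts cocompactly on $H_\ell$ and lifts to the spin cover. Then $\Lambda\backslash H_\ell\to X$ is a compact immersed totally geodesic Lagrangian.

\begin{Lemma}\label{lem:dense}
The quadratic forms $\varphi$ on $W$ for which the graph of $d\varphi$ is a closed real form are dense.
\end{Lemma}

\begin{proof}
Such a graph is $(1+iA)W$, with $A$ self-adjoint for $\mu$. For generic $A$ the operator $1+iA$ is invertible, and then the graph is a real form. The group $U(h,E)$ is dense in $G$, by the Cayley transform. So it suffices to show that $gW$ is closed for $g\in U(h,E)$.

The form $\mu|_W$ is defined and anisotropic over $E_0$. Hence arithmetic subgroups of its spin group act cocompactly on $H$. A sufficiently small one is torsion-free and maps into $g^{-1}\Gamma g$.
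\end{proof}

Fix $\ell=gW$, a group $\Lambda$ as above, and a lift of $\Lambda$. By Proposition~\ref{prop:weil}, the object $\sK_g\bone_W$ is $\Lambda$-equivariant. Let $E_{\ell,\Lambda}\in\cC$ be its image under the left adjoint of the restriction $\cC\to\cT^{h\Lambda}$. We define $\cA_X$ to be the full $\K$-linear subcategory of $\cC$ on all the objects $E_{\ell,\Lambda}$.

\begin{Proposition}\label{prop:proper}
The functor $\uHom(E_{\ell,\Lambda},-):\cC\to\T$ preserves colimits. The object $\uHom(E_{\ell,\Lambda},E_{\ell',\Lambda'})$ is a perfect $\K$-module. In particular, $\cA_X$ is proper.
\end{Proposition}

\begin{proof}
By Lemma~\ref{lem:null} and Proposition~\ref{prop:contraction},
\[\uHom(E_{\ell,\Lambda},F)=\RG(W,\sK_g^{-1}F)^{h\Lambda}\cong\big((\sK_g^{-1}F)_0\big)_{h\Lambda}[-n].\]
The right side preserves colimits.

The object of $\cT$ underlying $E_{\ell',\Lambda'}$ is $(\bigoplus_{\gamma\in\Gamma}\sA_SE_{\gamma\ell'})_{h\Lambda'}$. Up to shifts, we therefore have
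\[\uHom(E_{\ell,\Lambda},E_{\ell',\Lambda'})\cong
\bigoplus_{\gamma\in\Lambda\backslash\Gamma/\Lambda'}
\langle i\ell,\sA_SE_{\gamma\ell'}\rangle_{h(\Lambda\cap\gamma\Lambda'\gamma^{-1})}.\]
Note that $H_{i\ell}=H_\ell$. By Lemma~\ref{lem:vanishing}, the coefficients are perfect, and they vanish unless the closures of $H_\ell$ and $\gamma H_{\ell'}$ meet. In that case the distance between these subspaces is zero, since asymptotic geodesic rays in $B$ approach each other.

Both $\Lambda$ and $\Lambda'$ are cocompact, so only finitely many double cosets give subspaces within a given distance. For the same reason, $\Lambda\cap\gamma\Lambda'\gamma^{-1}$ acts cocompactly on the convex set of points within distance $1$ of both subspaces. The action is free, so this group has a classifying space of finite homotopy type. Hence the sum is a finite sum of perfect modules.
\end{proof}

\paragraph{Generation.}
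Fix $o\in H$. The next lemma says that a continuation map across a closed Lagrangian factors through a finite cover of that Lagrangian.

\begin{Lemma}\label{lem:closing}
Let $\Lambda\subset SO_0(n,1)$ be a torsion-free cocompact lattice with a lift to the spin cover. Let $F\in\cT^{h(\Lambda\times S)}$ satisfy $\RG(W,F)^{h\Lambda'}=0$ for every $\Lambda'\subset\Lambda$ of finite index. For $\epsilon>0$, put $L^\pm=e^{\pm\epsilon|w|_o^2}$. Then the map $\Hom(L^+,F)\to\Hom(L^-,F)$ induced by continuation is zero on cohomology.
\end{Lemma}

\begin{proof}
Put $P=\sA_SL^+$ and $I=(\epsilon/4,\epsilon/2)$.

\emph{Step 1: the support of $\Theta(P)$ in $H\times I$ has bounded image in $H$.}
The graph of $d(c|w|_p^2)$ is $(1+2icA_p)W$, where $A_p$ is $-1$ on $p$ and $+1$ on $p^\perp$. This is a real form. Its hyperbolic space $H_{p,c}$ is obtained from $H$ by a scalar rotation about $p$ through the angle $2\arctan(2c)$. For $c\neq0$, the closure of $H_{p,c}$ meets the closure of $H$ only at $p$.

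The nearest point projection to $H$ extends continuously to the closed ball minus $\partial H$. So it maps the closure of $H_{p,c}$ into a metric ball about $p$. The radius is independent of $p$, and it is bounded for $c$ in a compact subset of $\R\setminus0$. Consequently the closures of $H_{o,\epsilon}$ and $H_{p,-s}$ are disjoint when $s\in I$ and $p$ is far from $o$. The stalk of $\Theta(P)$ at $(p,s)$ then vanishes, by Proposition~\ref{prop:contraction}(a) and Lemma~\ref{lem:vanishing}(a).

\emph{Step 2: an equivariant morphism.}
Choose a small open cell $U\subset H\times I$ on which $s|w|_p^2\leq\epsilon|w|_o^2$. By Step 1 and residual finiteness, there is $\Lambda'\subset\Lambda$ of finite index with
\begin{equation}\label{eq:deep}
\Theta(\lambda P)|_U=0\qquad\text{for }1\neq\lambda\in\Lambda'.
\end{equation}
Put $M=\bigoplus_{\lambda\in\Lambda'}\lambda P$, and let $C$ be the cone of $M\to\prod_{\lambda\in\Lambda'}\lambda P$. The sheaves $\Theta(\lambda P)$ have locally finite supports on $H\times I$. As $\Theta$ preserves sums and products, $\Theta(C)$ vanishes there. The object $C$ is $S$-equivariant, hence null, so Proposition~\ref{prop:contraction}(b) gives $\RG(W,C)=0$. Therefore
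\[\Hom(\bone_W,M)^{h\Lambda'}=\Hom\Big(\bone_W,\prod_\lambda\lambda P\Big)^{h\Lambda'}=\Hom(\bone_W,P).\]
Let $f:\bone_W\to M$ be the $\Lambda'$-equivariant morphism corresponding to the composite $\bone_W\to L^+\to P$. Let $f':\bone_W\to M$ be the same composite followed by the inclusion of the summand $\lambda=1$. Then $f$ and $f'$ have the same projection to that summand.

\emph{Step 3: conclusion.}
The object $L_U=\int_Ue^{-s|w|_p^2}[\dim U]$ corepresents the functor $\RG(U,\Theta(-))$. By \eqref{eq:deep}, the projection $\Hom(L_U,M)\to\Hom(L_U,P)$ is an isomorphism. By the choice of $U$, the continuation map $L^-\to\bone_W$ factors through $L_U$. Hence $f$ and $f'$ agree on $L^-$.

A morphism $a:L^+\to F[m]$ extends by adjunction to an equivariant morphism $\tilde a:M\to F[m]$. The composite $\tilde af$ is $\Lambda'$-equivariant, so it vanishes by hypothesis. Thus $\tilde af'$ vanishes on $L^-$. This last composite is $L^-\to L^+\xrightarrow{a}F[m]$.
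\end{proof}

\begin{Proposition}\label{prop:generation}
The natural functor $D(\cA_X)\otimes_\K\T\to\cC$ is an equivalence.
\end{Proposition}

\begin{proof}
The functors $\uHom(E_{\ell,\Lambda},-)$ preserve colimits. They are therefore $\T$-linear, because $\T$ is generated by invertible objects. Their values on $\cA_X$ are $\K$-modules. Hence the functor is fully faithful. It remains to show that an object $F\in\cC$ annihilated by all of them is zero.

For quadratic forms on $W$, write $\varphi<\varphi'$ if $\varphi'-\varphi$ is positive definite. We claim that in this case, for all $c\in\R$,
\begin{equation}\label{eq:zero}
\Hom(e^{\varphi'+c},F)\longrightarrow\Hom(e^{\varphi+c},F)\quad\text{is zero on cohomology.}
\end{equation}
Twisting $F$, we may take $c=0$. By Lemma~\ref{lem:dense} there is $\varphi_0$ with $\varphi<\varphi_0<\varphi'$ whose graph is a closed real form $gW$. For small $|\epsilon|$, the object $\sK_ge^{\epsilon|w|_o^2}$ is a shift of $e^{\varphi_\epsilon}$, for a smooth path of quadratic forms $\varphi_\epsilon$. Tangent vectors to the Lagrangian Grassmannian are canonically quadratic forms, so the derivative of this path at $0$ is positive definite. Thus
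\[\varphi<\varphi_{-\epsilon}<\varphi_\epsilon<\varphi'\]
for small $\epsilon>0$. The equivalence $\sK_g$ takes the continuation map $L^-\to L^+$ to a generator of $\Hom(e^{\varphi_{-\epsilon}},e^{\varphi_\epsilon})$, hence to the continuation map up to a unit. Now Lemma~\ref{lem:closing}, applied to $\sK_g^{-1}F$, proves \eqref{eq:zero}.

Let $\mathcal Q$ be the vector space of quadratic forms on $W$. The evaluation map $m:W\to\mathcal Q^*$ is proper with finite fibers, so $m_*$ is conservative. Let $\Psi\in\Sh(\mathcal Q,\T)$ be the inverse Fourier transform of $m_*F$. For a nonempty bounded open convex set $U\subset\mathcal Q$, put $h_U(w)=\sup_{\varphi\in U}\varphi(w)$. On stalks one sees that $\int_{\varphi\in U}e^\varphi=e^{h_U}[-\dim\mathcal Q]$. By adjunction,
\[\Hom\big(e^c,\RG(U,\Psi)\big)=\Hom(e^{h_U+c},F)[\dim\mathcal Q],\]
and restriction maps correspond to continuation maps.

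Given $\psi\in U$, choose $\psi<\varphi<\varphi'$ with $\varphi'\in U$. A small convex neighborhood $U'\subset U$ of $\psi$ satisfies $h_{U'}\leq\varphi<\varphi'\leq h_U$. By \eqref{eq:zero}, restriction from $U$ to $U'$ is zero on cohomology. So the sheaf of $\K$-modules $\Hom(e^c,\Psi)$ has zero stalks for every $c$. Hence $\Psi=0$, and $F=0$.
\end{proof}

\section{Hochschild invariants of $\cA_X$}\label{sec:hochschild}

We now apply the contraction principle to symbols. It takes care of the group $\Gamma$, while the circle requires a separate computation.

\paragraph{The circle.}
Let $z\in H^2(BS)$ be the generator. It acts on every $S$-equivariant object.

\begin{Lemma}\label{lem:circle}
\begin{itemize}
\item[(a)] The object $(\Tr\sA_S)_{hS}$ is an invertible $\K$-module.
\item[(b)] For every $S\times S$-equivariant kernel $F$, the class $z$ acts nilpotently on $\uHom(\id_\cT,F)^{hS}$.
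\end{itemize}
\end{Lemma}

\begin{proof}
(a) Consider the sheaf $\cG:\theta\mapsto\sigma(\sK_\theta)_0$ on $S$. It takes values in $S$-equivariant objects, the action being conjugation. By \eqref{eq:mehler}, it is constant of rank one on the arc $0<\theta<2\pi$. Near $\theta=0$, write $\sK_\theta=\sK_\pi\sK_{\theta+\pi}$. Then \eqref{eq:symbol} identifies $\cG$ with the sheaf $\int_Ve^{c\mu}$, where $c=c(\theta+\pi)$ passes through zero.

Split $V=V_+\oplus V_-$ into definite subspaces of complex dimensions $n$ and $1$. Over $c\geq0$, restriction to $V_-$ maps $\cG$ to the sheaf $\int_{V_-}e^{c\mu}$, which is constant. This map is an isomorphism for $c>0$. At $c=0$ it is multiplication by the Euler class of $V_+$, namely $\pm z^n$. Over $c\leq0$, the same argument with the two subspaces exchanged gives $\pm z$.

The object $\int_S\cG$ is the fiber of the difference of the two maps from the stalk at $0$ to the sections over the arc. So it is the fiber of an endomorphism
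\[az^n-bz\]
of the trivial object $\bone$, where $a,b$ are units in $H^*(BS,\K)=\K[[z]]$. Since $n\geq2$, this is $z$ times a unit. Thus $\sigma(\sA_S)_0$ is a shift of the cone of $z$, which is the induced module $C_*(S,\K)$ up to shift. Its coinvariants have rank one.

(b) Let $i$ be the inclusion of $0$ in $V$, and $j$ the inclusion of its complement. We have $\uHom(\id_\cT,\sA_S)=i^!\sigma(\sA_S)$, which is the fiber of
\[i^*\sigma(\sA_S)\longrightarrow i^*j_*j^*\sigma(\sA_S).\]
The class $z$ is nilpotent on the source by the proof of (a). It is nilpotent on the target because $z^{n+1}=0$ in $H^*_S(V\setminus0)$. By \eqref{eq:invariants}, $z$ is therefore a nilpotent endomorphism of the identity functor of $\cT^{hS}$. The action in (b) is precomposition with this endomorphism.
\end{proof}

\paragraph{Duality.}

\begin{Proposition}\label{prop:duality}
For $F\in\End(\cC)$ there is a natural isomorphism
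\[\uHom(\id_\cC,F)\cong\Tr_\cC(F)[n].\]
It is linear over $H^*(\Gamma,\K)$.
\end{Proposition}

\begin{proof}
Regard $F$ as a $\Pi\times\Pi$-equivariant kernel, and put $P=\uHom(\id_\cT,F)^{h\Gamma}$. The central element $-1\in S$ gives an equivariant isomorphism $\sK_\pi F\cong F$. Since $\sigma(\sK_\pi)=\bone_V$, we obtain $\Pi$-equivariant isomorphisms
\[\uHom(\id_\cT,F)\cong\uHom(\sK_\pi,F)\cong\RG(V,\sigma F).\]
Lemma~\ref{lem:null}, Proposition~\ref{prop:contraction} and \eqref{eq:symbol} now give $S$-equivariant isomorphisms
\[P\cong\big(\sigma(F)_0\big)_{h\Gamma}[-2n]\cong(\Tr_\cT F)_{h\Gamma}[n+1].\]

The cone of the norm map $P_{hS}[1]\to P^{hS}$ is $P^{hS}[z^{-1}]$. Taking $\Gamma$-invariants is a finite limit, so it commutes with inverting $z$. By Lemma~\ref{lem:circle}(b), the cone vanishes. Using \eqref{eq:invariants}, we conclude that
\[\uHom(\id_\cC,F)=P^{hS}\cong P_{hS}[1]\cong(\Tr_\cT F)_{h\Pi}[n]=\Tr_\cC(F)[n].\]
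A class in $H^*(\Gamma,\K)$ acts by an endomorphism of the equivariant sheaf $\sigma F$. So linearity follows from the naturality of Proposition~\ref{prop:contraction}(c).
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:main}.}
Write $\cA=\cA_X$.

(1) Properness is Proposition~\ref{prop:proper}. By Proposition~\ref{prop:generation}, we have $\End(\cC)=D(\cA^e)\otimes_\K\T$, and $D(\cA^e)$ embeds fully faithfully in this category. Applying Proposition~\ref{prop:duality} to a bimodule $M$ gives a natural isomorphism
\[\Hom_{\cA^e}(\cA,M)\cong\cA\otimes_{\cA^e}M\,[n].\]
The right side preserves sums. Hence the diagonal bimodule is compact, and $\cA$ is smooth. Taking $M=\cA^e$ shows that the bimodule dual of $\cA$ is $\cA[n]$. Thus $HH_*(\cA)$ contains a nondegenerate class of parity $n$.

(2) By \eqref{eq:invariants} and Lemma~\ref{lem:vanishing}(b), the Hochschild complex of $\cA$ is
\begin{equation}\label{eq:trace}
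\Tr_\cC(\id)=\Big(\bigoplus_{\gamma\in\Gamma}\Tr(\sA_S\sK_\gamma)\Big)_{h\Pi}=\mathcal L_{h\Gamma},
\qquad \mathcal L=(\Tr\sA_S)_{hS}.
\end{equation}
Here $\mathcal L$ is the Hochschild complex of $\cT^{hS}$ over $\T$. The isomorphism \eqref{eq:trace} is induced by the $\Gamma$-invariant induction functor $\cT^{hS}\to\cC$, whose right adjoint preserves colimits. It is therefore equivariant for Connes' circle.

The action of $\Gamma$ on $\cT^{hS}$ extends to $G$. So the product of $G$ with Connes' circle acts on $\mathcal L$, which is an invertible $\K$-module by Lemma~\ref{lem:circle}(a). By $(*)$ this action is trivial. Hence
\[HH_*(\cA)\cong H_*(X,\K)\otimes_\K\mathcal L,\]
and the circle acts trivially on the Hochschild complex. In particular, the nondegenerate class found in (1) lifts to a class $\omega\in HC^-_*(\cA)$.

(3) The category $\cC=(\cT^{hS})^{h\Gamma}$ is a module over the symmetric monoidal category of local systems on $X=B\Gamma$. So $\cA$ is linear over the commutative algebra $R=C^*(X,\K)$, and there is an algebra map
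\[\rho:H^*(X,\K)\longrightarrow HH^*(\cA).\]
By Proposition~\ref{prop:duality} and part (2), the target is isomorphic as an $H^*(X,\K)$-module to a shift of $H_*(X,\K)$. By Poincar\'e duality it is free of rank one. Hence $\rho$ is injective, and comparing dimensions shows that it is bijective.

(4) Choose a commutative dg model for $R$, and represent the endomorphisms of a split-generator of $\cA$ by a dg $R$-algebra $A$. Let $\tau_a\in R$ be cocycles representing a basis of $H^*(X,\C)$, and let $t_a$ be the dual coordinates. The element $\tau=\sum_at_a\tau_a$ is even, closed and central in $A[[t]]$. Taking it as curvature defines a deformation $A_\tau$ of $A$.

The inclusion of $R[[t]]$ as cochains of length zero is a multiplicative chain map to the Hochschild cochain complex of $A_\tau$. Modulo the $t_a$ it induces $\rho$. Both complexes are complete and topologically free over $\C[[t]]$, so the map is a quasi-isomorphism. Thus, as $\Z/2\Z$-graded algebras,
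\[HH^*(A_\tau)\cong H^*(X,\C)[[t]].\]
The Kodaira--Spencer map sends $\partial/\partial t_a$ to $[\tau_a]$. So the deformation is versal, and the multiplication on the tangent sheaf is the constant cup product. Since $X$ is aspherical, this is its big quantum product. \qed

\begin{thebibliography}{99}
\bibitem{AFOOO} M.~Abouzaid, K.~Fukaya, Y.-G.~Oh, H.~Ohta, K.~Ono, \emph{Quantum cohomology and split generation in Lagrangian Floer theory}, arXiv:2606.12257.
\bibitem{CLT} A.~C\u ald\u araru, S.~Li, J.~Tu, \emph{Categorical primitive forms and Gromov--Witten invariants of $A_n$ singularities}, Int. Math. Res. Not. (2021).
\bibitem{CT} A.~C\u ald\u araru, J.~Tu, \emph{Effective categorical enumerative invariants}, arXiv:2404.01499.
\bibitem{Cos} K.~Costello, \emph{The partition function of a topological field theory}, J. Topol. 2 (2009).
\bibitem{DA} A.~D'Agnolo, \emph{On the Laplace transform for tempered holomorphic functions}, Int. Math. Res. Not. (2014).
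\bibitem{Dyc} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).
\bibitem{Efi} A.~Efimov, \emph{Homological mirror symmetry for curves of higher genus}, Adv. Math. 230 (2012).
\bibitem{Gan} S.~Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.
\bibitem{GKS} S.~Guillermou, M.~Kashiwara, P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).
\bibitem{GH} S.~Gurevich, R.~Hadani, \emph{The geometric Weil representation}, Selecta Math. 13 (2007).
\bibitem{HY} Y.~He, Z.~Yang, \emph{Categorical enumerative invariants and semisimple cohomological field theories}, arXiv:2612.40500.
\bibitem{IT} K.~Igusa, G.~Todorov, \emph{Continuous cluster categories I}, Algebr. Represent. Theory 18 (2015).
\bibitem{Kon} M.~Kontsevich, \emph{Homological algebra of mirror symmetry}, Proc. ICM (Z\"urich, 1994).
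\bibitem{KM} S.~Kudla, J.~Millson, \emph{The theta correspondence and harmonic forms I}, Math. Ann. 274 (1986).
\bibitem{KSZ} C.~Kuo, V.~Shende, B.~Zhang, \emph{On the Hochschild cohomology of Tamarkin categories}, arXiv:2312.11447.
\bibitem{NS} D.~Nadler, V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.
\bibitem{PS} J.~Pascaleff, N.~Sibilla, \emph{Fukaya categories of higher-genus surfaces and pants decompositions}, arXiv:2103.03366.
\bibitem{Sch} P.~Scholze, \emph{Wild Betti sheaves}, preprint (2025).
\bibitem{Sei} P.~Seidel, \emph{Homological mirror symmetry for the genus two curve}, J. Algebraic Geom. 20 (2011).
\bibitem{She} N.~Sheridan, \emph{Homological mirror symmetry for Calabi--Yau hypersurfaces in projective space}, Invent. Math. 199 (2015).
\bibitem{Tam} D.~Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.
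\bibitem{Tam2} D.~Tamarkin, \emph{Microlocal category}, arXiv:1511.08961.
\bibitem{Tsy} B.~Tsygan, \emph{A microlocal category associated to a symplectic manifold}, arXiv:1512.02747.
\end{thebibliography}

\end{document}
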